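\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\sg}{\operatorname{sc}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ts}{t_\star}
\newcommand{\ys}{y_\star}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}

\begin{document}

\title{The structure of blow-ups in contagious McKean--Vlasov systems with common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all the blow-ups of the contagious McKean--Vlasov problem with a common noise, also known as the supercooled Stefan problem with transport noise, for every feedback strength and every initial law. There are finitely many blow-ups after any positive time, and at most one from a deterministic start. Almost surely, each of them happens as the common noise reaches a new local low. At that instant the density is smooth up to the boundary, where it takes the critical value with a strictly positive slope. The loss approaches its jump with exponent $1/4$, and its scaling limit is the square root of a Brownian running maximum. This mechanism relies on the noise, and it takes over however weak the noise is. At all other times the loss is H\"older continuous of an order above $1/2$, although its derivative vanishes almost everywhere.
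\end{abstract}

\section{Introduction}

The subject of this paper is the conditional McKean--Vlasov problem
\begin{equation}\label{CMV}\tag{CMV}
\begin{cases}
X_t=X_0+\sqrt{1-\rho^2}\,B_t+\rho B^0_t-\alpha L_t\\
\tau=\inf\{t\ge0: X_t\le 0\}\\
L_t=\mathbb P(\tau\le t\mid B^0),
\end{cases}
\end{equation}
where $\alpha>0$, $\rho\in(0,1)$, and the start point $X_0\in(0,\infty)$ and the Brownian motions $B$ and $B^0$ are independent. The unknown is the loss process $L$, which is increasing and c\`adl\`ag with $L_0=0$. In models of systemic risk, $X$ is the distance-to-default of a typical bank, the common noise $B^0$ represents the market, and $\alpha L$ is the damage done by earlier defaults. Closely related equations describe networks of excitatory neurons \cite{DIRT} and the freezing of a supercooled liquid \cite{LS24}.

Ledger and S{\o}jmark \cite{LS20} proved that \eqref{CMV} is well-posed in the weak feedback regime, where $X_0$ has a density bounded by a constant below $\alpha^{-1}$. In that regime $L$ is continuous. Outside it, $L$ can jump, meaning that a positive fraction of the system defaults at once. For a deterministic $X_0$, this has probability strictly between $0$ and $1$, whatever the value of $\alpha$ \cite[Thm.~2.1]{LS21}. We determine how many such events there can be, what sets them off, and how the system behaves around them and between them. No condition is placed on $\alpha$, $\rho$ or the law $\nu_0$ of $X_0$.

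\subsection{Physical solutions and their blow-ups}

A jump of $L$ is called a \emph{blow-up}. Write
\[
\nu_t=\mathbb P(X_t\in\cdot\,,\,t<\tau\mid B^0),\qquad \nu_{t-}=\mathbb P(X_{t-}\in\cdot\,,\,t\le\tau\mid B^0).
\]
For $t>0$ these measures have densities $V_t$ and $V_{t-}$. The equation leaves the size of a jump undetermined, and we adopt the usual physical jump condition
\begin{equation}\label{PJC}\tag{PJC}
\Delta L_t=\inf\{x>0:\nu_{t-}([0,\alpha x])<x\},\qquad t>0.
\end{equation}

By a \emph{physical solution} we mean a process $L$ with two properties. First, it is adapted to a filtration $(\mathcal F_t)$, satisfying the usual conditions, in which $B^0$ is a Brownian motion. Second, almost every realisation of $(B^0,L)$ satisfies \eqref{CMV} and \eqref{PJC} when it is held fixed and probabilities are taken over $(X_0,B)$. This includes every $B^0$-adapted solution of \eqref{CMV} that satisfies \eqref{PJC}. For existence, see \cite[Sect.~4]{LS24}. Our results apply to every physical solution, so uniqueness plays no role.

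\subsection{PDE viewpoint and a heuristic}

Between blow-ups, the density formally solves
\[
dV_t=\tfrac12\partial_{xx}V_t\,dt-\rho\,\partial_xV_t\,dB^0_t+\alpha\,\partial_xV_t\,dL_t,\qquad V_t(0)=0.
\]
For $\rho=0$ this is the supercooled Stefan problem, and blow-ups are driven by diffusion. Herrero and Vel\'azquez \cite{HV} found that the front can then cover a distance of order $(s\log|\log s|)^{1/2}$ in the last $s$ units of time before a blow-up.

A common noise suggests another scenario. Ignore diffusion, and suppose that $\alpha V$ crosses the critical level $1$ with slope $\kappa>0$ at a distance $x$ from the boundary. To bring this crossing to the boundary, the noise must fall by $\int_0^x(1-\alpha V)\approx\kappa x^2/2$, since the feedback supplies the remaining displacement. In time $s$ the noise moves by about $s^{1/2}$, which gives $x\approx s^{1/4}$. This is much larger than the diffusive length $s^{1/2}$, so it was consistent to ignore diffusion.

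Consistency does not show that the scenario occurs. The diffusive mechanism competes with it, the crossing could be degenerate, and nothing is known in advance about the density near a boundary as rough as a Brownian path. We prove that, almost surely, every blow-up is of this kind.

\subsection{Recent history of the problem}

Physical solutions were introduced for $\rho=0$ by Delarue, Inglis, Rubenthaler and Tanr\'e \cite{DIRT}, and their regularity up to a first explosion time was studied in \cite{HLS,NS}. The later results closest to ours are as follows.
\begin{itemize}
\item For $\rho=0$, \cite{LS20} uses interior analyticity to prove uniqueness for a short time after a blow-up. The obstacle to going further is that the density might become flat or oscillatory at the critical level near the origin.
\item For $\rho=0$, Delarue, Nadtochiy and Shkolnikov \cite{DNS} prove global regularity and uniqueness for bounded initial densities that change monotonicity finitely often on compacts.
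\item For $\rho=0$ and any initial density, Mu\~noz \cite{Mun} proves that blow-ups do not accumulate at positive times and that $L$ is smooth outside a locally finite subset of $(0,\infty)$.
\item For $\rho>0$, the papers \cite{LS21,HPRRS,LS24} construct global solutions, and \cite{LS21,LS24} show that blow-ups occur with positive probability.
\item For $\rho>0$ without feedback, Krylov proves H\"older regularity at the boundary by means of his square root law \cite{Kry03}. In \cite{Kry13} he shows, for a sufficiently strong noise, that the conditional law of an exit time is singular.
\end{itemize}
For $\rho>0$ and strong feedback, we know of no earlier result on the number of blow-ups, the profile or rate at a blow-up, or the regularity of $L$ between blow-ups.

We borrow several ideas. Counting sign changes goes back to Sturm (see \cite{Ang,Kar}), and level curves and oscillation counts are used for the noiseless problem in \cite{FPHO,DNS,Mun}. Section 4 combines a local form of the comparison argument of \cite{LS20} with Krylov's square root law and a theorem of Mallein and Mi{\l}o\'s \cite{MM}. The main novelty is in Section 3.

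\subsection{Overview of the paper and main results}

In Section 2 we show, for any continuous path in place of $B^0$, that there are finitely many blow-ups after any positive time, with an explicit bound on their total number for natural initial laws (Theorem \ref{thm:finite}). Section 3 contains the main result (Theorem \ref{thm:main}). Almost surely, at every blow-up time $\ts$,
\[
\alpha V_{\ts-}(x)=1+\kappa x+O(x^2)\quad\text{with }\kappa>0,
\]
and, for some $\delta>0$,
\[
\alpha(L_{\ts-}-L_{\ts-s})\sim\Bigl(\frac{2\rho}{\kappa}\min_{s\le r\le\delta}\bigl(B^0_{\ts-r}-B^0_{\ts}\bigr)\Bigr)^{1/2}=s^{1/4+o(1)}\quad\text{as }s\downarrow0 .
\]
We also identify the scaling limit of the left-hand side (Theorem \ref{thm:limit}). Section 4 treats all remaining times (Theorem \ref{thm:between}). There the density vanishes at the boundary and $L$ is H\"older of an order above $1/2$. In particular, the flat and oscillatory states that obstruct the argument of \cite{LS20} never appear at a positive time.

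\section{Finitely many blow-ups for any common path}

The arguments of this section are pathwise. They use only the continuity of $B^0$, and they also apply when $\rho=0$.

\subsection{The problem in a moving domain}

Dividing $X$ by $\sqrt{1-\rho^2}$ and renaming $X_0$ and $\alpha$, we may write
\[
X_t=X_0+B_t-g_t,\qquad g=\Lambda+b,\qquad \Lambda=\alpha L,\qquad b=-\sigma B^0,\qquad\sigma=\frac{\rho}{\sqrt{1-\rho^2}} .
\]
All our statements are invariant under this change, with $\sigma$ taking the place of $\rho$ in the formulae. We use $\bP$ and $\bE$ for probabilities over $(X_0,B)$ with $(b,\Lambda)$ fixed, and $\mathbb P$ for the law of $(b,\Lambda)$. The heat semigroup is $P_t\varphi(y)=\bE\varphi(y+B_t)$.

Let $u(t,\cdot)$ and $u(t-,\cdot)$ be the densities of $X_0+B_t$ on $\{t<\tau\}$ and on $\{t\le\tau\}$, multiplied by $\alpha$. Thus $\alpha V_t(x)=u(t,g_t+x)$ and $\alpha V_{t-}(x)=u(t-,g_{t-}+x)$. For $0<r<t$ and bounded $\varphi$, set
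\begin{equation}\label{Q}
Q_{r,t-}\varphi(y)=\mathbf 1_{y>g_{t-}}\,\bE\bigl[\varphi(y+B_{t-r});\ y+B_s>g_{t-s}\text{ for }0<s\le t-r\bigr]
\end{equation}
and $Q_{r,t}\varphi=\mathbf 1_{(g_t,\infty)}Q_{r,t-}\varphi$. By time reversal we may take $u(t)=Q_{r,t}u(r)$ and $u(t-)=Q_{r,t-}u(r)$. We call $s\mapsto(t-s,y+B_s)$ the backward path from $(t,y)$.

We record some standard consequences. Since $g$ only jumps upwards, $\Omega=\{(t,y):t>0,\ y>g_t\}$ is open. By the strong Markov property, $Q_{r,t}\varphi(y)$ solves $\partial_t=\frac12\partial_{yy}$ in $\Omega\cap\{t>r\}$, so it is analytic in $y$. Holding $g$ at the value $g_{t-}$ from time $t$ onwards shows that $Q_{r,t-}\varphi$ is analytic on $(g_{t-},\infty)$, and that there it is the locally smooth limit of $Q_{r,s}\varphi$ as $s\uparrow t$. Moreover,
\begin{equation}\label{ubound}
0\le u(t)\le u(t-)\le P_{t-r}u(r)\le \alpha P_t\nu_0\le\alpha(2\pi t)^{-1/2}.
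\end{equation}
In particular $u(t-,y)\to0$ as $y\to\infty$. By the support theorem, $u(t-,y)>0$ for $y>g_{t-}$. Throughout, $K\ge1$ denotes a bound for $u$ on the range of times under consideration.

Our basic object is
\[
\Phi(t,y)=y-\alpha+\int_y^\infty u(t,z)\,dz,\qquad v=\partial_y\Phi=1-u,
\]
with the same definitions at $t-$. The function $\Phi$ solves the heat equation in $\Omega$ and is $K$-Lipschitz in $y$. Since $\int u(t,z)dz=\alpha-\Lambda_t$, we have
\begin{equation}\label{Phi}
\Phi(t,g_t)=\Phi(t-,g_{t-})=b_t,\qquad \Phi(t)\le P_{t-r}\Phi(r),
\end{equation}
and \eqref{PJC} becomes
\begin{equation}\label{PJC2}
g_t=\inf\{y>g_{t-}:\Phi(t-,y)>b_t\}.
\end{equation}

\subsection{Counting the blow-ups}

Let $\sg(\varphi)$ be the number of sign changes of $\varphi$, that is, the supremum of those $k$ for which there are $y_0<\dots<y_k$ with $\varphi(y_{i-1})\varphi(y_i)<0$ for each $i$. Put $N_t=\sg(v(t,\cdot))$. The following lemma shows that $N$ is non-increasing.

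\begin{lem}[Sign changes]\label{lem:sturm}
If $\varphi$ is bounded and vanishes on $(-\infty,g_r]$, then
\[
\sg(1-Q_{r,t}\varphi)\le\sg(1-Q_{r,t-}\varphi)\le\sg(1-\varphi).
\]
\end{lem}

\begin{proof}
Two operations never increase $\sg$. One is applying $P_s$, by the total positivity of the Gaussian kernel \cite[Ch.~5]{Kar}. The other is taking a function that is positive near $-\infty$ and resetting it to $1$ on a left half-line. The latter gives the first inequality.

For the second, take nested partitions of $[r,t]$ with vanishing mesh. Apply the two operations alternately to $1-\varphi$, resetting to the left of $g_s$ at each interior partition point $s$ and to the left of $g_{t-}$ at the end. The result is one minus the right-hand side of \eqref{Q}, with the constraint imposed only at partition points. As $g$ is right-continuous, this converges to $1-Q_{r,t-}\varphi(y)$ unless $-y$ is an atom of $\inf_{0<s\le t-r}(B_s-g_{t-s})$. Any finite alternation of signs in the limit can be realised away from these countably many points, so it is already present in the approximations.
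\end{proof}

\begin{thm}[Finitely many blow-ups]\label{thm:finite}
Replace $B^0$ by any continuous function starting at zero, and let $L$ solve \eqref{CMV} and \eqref{PJC}. Then $L$ has finitely many jumps in $[\eps,\infty)$ for every $\eps>0$. If $X_0$ is deterministic, $L$ has at most one jump. If $X_0$ has a density $V_0$ and $\{V_0>\alpha^{-1}\}$ is a union of $k$ intervals, $L$ has at most $k$ jumps.
\end{thm}

\begin{proof}
We first show that $N_t<\infty$ for all $t>0$. Fix $r\in(0,t)$ and an affine function $z$ with $z(r)<g_r$ and $z(t)>g_t$. Let $t_0\le t$ be the first time after $r$ at which $g\le z$. As $g$ has no downward jumps, $g_{t_0}=z(t_0)$ and $g\ge z$ on $[r,t_0]$. Comparing with Brownian motion killed on a line gives $u(t_0,y)\to0$ as $y\downarrow g_{t_0}$. Hence the analytic function $v(t_0,\cdot)$ tends to $1$ at both ends of $(g_{t_0},\infty)$ and has finitely many zeros. Therefore $N_t\le N_{t_0}<\infty$.

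Next suppose that $L$ jumps at $t$. By \eqref{PJC2}, the function $\Phi(t-,\cdot)-b_t$ is non-positive on $[g_{t-},g_t]$ and vanishes at both ends. It is not constant on any subinterval, because $v(t-,\cdot)$ is analytic and tends to $1$. So there are $g_{t-}<y_1<y_2<g_t$ with $v(t-,y_1)<0<v(t-,y_2)$. These two sign changes disappear in the jump, and thus
\[
N_t\le\sg(v(t-,\cdot))-2\le N_r-2\qquad\text{for }r<t.
\]
Consequently there are at most $N_r/2$ jumps after any time $r>0$.

Finally, $\|Q_{\delta,t}(\alpha P_\delta\nu_0)-u(t)\|_{L^1}\le\Lambda_\delta\to0$ as $\delta\downarrow0$. Lemma \ref{lem:sturm} then gives $N_t\le\sup_{\delta>0}\sg(1-\alpha P_\delta\nu_0)$. This is at most $2$ for a Dirac mass and at most $2k$ in the last case of the statement.
\end{proof}

\subsection{Critical times}

Every $t>0$ has a left neighbourhood on which $N$ is constant. On such an interval we can follow the first point where the density is critical.

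\begin{lem}[The gap]\label{lem:gap}
Suppose $N$ is constant on an open interval $J$. Then $g$ is continuous on $J$, and all zeros of $v(t,\cdot)$ are simple for $t\in J$. If $N>0$ on $J$, the smallest zero $\gamma_t$ is smooth in $t$, and the functions $M_t=\Phi(t,\gamma_t)$ and $G_t=M_t-b_t$ satisfy
\begin{equation}\label{MG}
M_t'=\tfrac12\partial_yv(t,\gamma_t)<0,\qquad 0<G_t\le\gamma_t-g_t .
\end{equation}
\end{lem}

\begin{proof}
A jump would decrease $N$. If $v(t,\cdot)$ has a zero $y$ of order $n\ge2$, then by Taylor's formula $s^{-n/2}v(t-s,y+\sqrt s\,x)$ converges to a non-zero multiple of the $n$th Hermite polynomial, which has $n$ simple real roots. Thus $v(t-s,\cdot)$ changes sign at least $n$ times near $y$, whereas $v(t,\cdot)$ does so at most once. Sign changes elsewhere persist, so $N_{t-s}>N_t$, a contradiction. Hence there are exactly $N$ zeros, all simple, and they are smooth by the implicit function theorem. For \eqref{MG}, use $\partial_t\Phi=\frac12\partial_yv$ and $G_t=\int_{g_t}^{\gamma_t}v(t,y)dy$, where $0<v\le1$.
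\end{proof}

We call $\ts>0$ \emph{critical} if $N$ is positive to the left of $\ts$ and $\liminf_{t\uparrow\ts}(\gamma_t-g_t)=0$. Since $M$ is monotone and $b$ is continuous, we then have
\begin{equation}\label{Gzero}
G_t\to0\quad\text{and}\quad M_t\to b_{\ts}\qquad\text{as }t\uparrow\ts .
\end{equation}

\begin{lem}[Non-critical times]\label{lem:noncrit}
Every blow-up time is critical. If $\ts>0$ is not critical, then $u$ is bounded by a constant $c<1$ on a neighbourhood of $(\ts,g_{\ts})$.
\end{lem}

\begin{proof}
At a blow-up time, \eqref{PJC2} and analyticity give points $y>g_{\ts-}$, arbitrarily close to $g_{\ts-}$, with $v(\ts-,y)<0$. For each of them, $\gamma_t<y$ once $t$ is close to $\ts$. So $\ts$ is critical.

If $\ts$ is not critical, then $g$ is continuous at $\ts$ and $u<1$ on $[\ts-\delta,\ts)\times(-\infty,g_{\ts}+\delta]$ for some $\delta>0$. Start a backward path from a point of $[\ts-\delta/2,\ts)\times(-\infty,g_{\ts}+\delta/2]$. With probability at least some $c_0>0$, uniform in the starting point, it stays below $g_{\ts}+\delta$ until time $\ts-\delta$ and ends below $g_{\ts-\delta}$. It is then killed before it leaves the larger box. By the strong Markov property, $u\le1-c_0$ on the smaller box, and by continuity also on its top edge. The bound $u(t)\le P_{t-\ts}u(\ts)$ extends this, with $c_0/2$ in place of $c_0$, to later points near $(\ts,g_{\ts})$.
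\end{proof}

\section{Profile and rate at a blow-up}

From now on $B^0$ is a Brownian motion, $\rho\in(0,1)$, and $L$ is a physical solution.

\begin{thm}[Structure of blow-ups]\label{thm:main}
Almost surely, every critical time is a blow-up time, and every blow-up time $\ts$ has the following properties.
\begin{enumerate}[(i)]
\item The density $V_{\ts-}$ belongs to $C^\infty[0,\infty)$, with $\alpha V_{\ts-}(0)=1$ and $\kappa:=\alpha V_{\ts-}'(0)>0$. After the jump, $0<\alpha V_{\ts}(0+)<1$.
\item There is $\delta>0$ such that $B^0_t>B^0_{\ts}$ for all $t\in[\ts-\delta,\ts)$.
\item Let $I(s)=\min_{s\le r\le\delta}(B^0_{\ts-r}-B^0_{\ts})$. Then, as $s\downarrow0$, we have $I(s)=s^{1/2+o(1)}$ and
\[
\alpha(L_{\ts-}-L_{\ts-s})\sim\sqrt{2\rho I(s)/\kappa}.
\]
\end{enumerate}
\end{thm}

By (ii), $L$ is almost surely continuous at any fixed time. The fluctuations in (iii) have a universal law.

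\begin{thm}[Scaling limit]\label{thm:limit}
Let $\ts$ be a random time that is a blow-up time on an event $E$ of positive probability. Under $\mathbb P(\,\cdot\mid E)$, as $\eps\downarrow0$,
\[
\Bigl(\sqrt{\frac{\kappa}{2\rho}}\;\frac{\alpha(L_{\ts-}-L_{(\ts-\eps s)-})}{\eps^{1/4}}\Bigr)_{s\ge0}\ \Longrightarrow\ \Bigl(\sqrt{\max_{r\le s}W_r}\Bigr)_{s\ge0}
\]
in the topology of locally uniform convergence, where $W$ is a standard Brownian motion.
\end{thm}

Both theorems rest on the fact that, before a critical time, the boundary stays much further than the diffusive distance from the critical curve $\gamma$. We state this now and prove it in Section \ref{sec:sep}.

\begin{prop}[Separation]\label{prop:sep}
Almost surely, for every critical time $\ts$, every $p\in(\frac14,\frac12)$ and every $\beta\in(\frac12,1)$, there is $h>0$ such that
\[
\gamma_t-g_r\ge(\ts-r)^p\quad\text{and}\quad G_r\ge(\ts-r)^\beta\qquad\text{for }\ts-h\le r\le t<\ts .
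\]
\end{prop}

We will use the following stopping times. Let $q>0$ be rational. If $N$ is a positive constant on $[q-\delta,q]$ for some $\delta>0$, put $S_q=\inf\{t>q:N_t<N_q\}$. Otherwise put $S_q=q$. For $\ell>0$, let
\[
T_\ell=\inf\{t\in[q,S_q):G_t\le\ell\}\wedge S_q .
\]
These times are bounded, because $N_t=0$ for $t>\alpha^2/2\pi$ by \eqref{ubound}. By Lemma \ref{lem:gap}, $T_\ell\uparrow S_q$ as $\ell\downarrow0$, and each critical time equals $S_q$ for some $q<S_q$. Since $M$ decreases and $G$ is positive before $S_q$,
\begin{equation}\label{passage}
S_q-T_\ell\le\inf\{s\ge0:b_{T_\ell+s}-b_{T_\ell}=\ell\}.
\end{equation}

\subsection{Two pathwise estimates}

The first estimate says that a separated point hardly feels the boundary.

\begin{lem}[Smoothness at separated points]\label{lem:smooth}
Let $0<p<\frac12$, $a>0$ and $0<\delta\le1$ with $\delta<t$. Suppose that $g_{t-s}\le y-as^p$ for $0<s\le\delta$. For bounded $\varphi$, the function $w=Q_{t-\delta,t-}\varphi$ extends from $(y,\infty)$ to a smooth function on $[y,\infty)$, and for every $n\ge0$,
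\[
\int_y^\infty|w-P_\delta\varphi|\,dz+\sup_{[y,\infty)}|\partial^n(w-P_\delta\varphi)|\le C\|\varphi\|_\infty\exp(-c\,\delta^{2p-1}).
\]
In particular, $\sup_{[y,\infty)}|\partial^nw|\le C\|\varphi\|_\infty\delta^{-n/2}$. The constants depend only on $n$, $p$ and $a$.
\end{lem}

\begin{proof}
Let $s_j=2^{-j}\delta$, $\varphi_0=\varphi$, $\varphi_j=Q_{t-\delta,t-s_j}\varphi$ and $f_j=P_{s_j}\varphi_j$. Then $f_0=P_\delta\varphi$, and $f_j\to w$ pointwise on $(y,\infty)$. With $s=s_{j+1}$ we have $f_j-f_{j+1}=P_se_j$, where $e_j=P_s\varphi_j-\varphi_{j+1}$. Since $g\le y-as^p$ on $[t-2s,t-s]$,
\[
|e_j(z)|\le\|\varphi\|_\infty\,\bP\bigl(z+\min_{[0,s]}B\le y-as^p\bigr).
\]
Differentiate the Gaussian kernel, and apply Cauchy--Schwarz and the Markov property. For $z\ge y$ this gives
\begin{align*}
|\partial^nP_se_j(z)|&\le C_n\|\varphi\|_\infty s^{-n/2}\,\bP\bigl(z+\min_{[0,2s]}B\le y-as^p\bigr)^{1/2}\\
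&\le C_n\|\varphi\|_\infty s^{-n/2}\exp\bigl(-(as^p+z-y)^2/8s\bigr).
\end{align*}
Summing over $j$ proves all the claims.
\end{proof}

The second estimate limits the speed of the boundary while $b$ is well below the values of $\Phi$ ahead of it.

\begin{lem}[Speed of the boundary]\label{lem:speed}
Let $g$ be continuous on $[r_0,r_1]$, and let $D>0$ and $y,c\in\mathbb R$. Suppose that $g_{r_0}<y-D$, that $\Phi(r_0,\cdot)\ge c$ on $[y-2D,y+D]$, and that
\[
b_s<c-K(r_1-r_0)/D\qquad\text{for all }s\in[r_0,r_1].
\]
Then $g_{r_1}<y$.
\end{lem}

\begin{proof}
Let $U=D/(r_1-r_0)$. If the claim fails, there is a first time $s\le r_1$ at which $g$ meets the line $y-D+U(s-r_0)$. The backward path from $(s,z)$, with $z\ge g_s$, can be killed only if it meets this line, which has probability at most $e^{-2U(z-g_s)}$. Hence
\[
P_{s-r_0}\Phi(r_0)(g_s)-\Phi(s,g_s)=\int_{g_s}^\infty\bigl(P_{s-r_0}u(r_0)-u(s)\bigr)dz\le\frac K{2U}.
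\]
As $g_s\in[y-D,y]$ and $\Phi$ is $K$-Lipschitz,
\[
P_{s-r_0}\Phi(r_0)(g_s)\ge c-K\,\bE(|B_{s-r_0}|-D)^+\ge c-\frac K{4U}.
\]
Therefore $b_s=\Phi(s,g_s)\ge c-3K/(4U)$, contrary to the assumption.
\end{proof}

\subsection{The profile is non-degenerate}

Let $\ts$ be critical and put $\ys=g_{\ts-}$. We work on the event of Proposition \ref{prop:sep}. Letting $t\uparrow\ts$ along a sequence with $\gamma_t\to\ys$, we find, for each $p\in(\frac14,\frac12)$,
\begin{equation}\label{sepstar}
g_{\ts-s}\le\ys-s^p\qquad\text{for all small }s>0 .
\end{equation}
By Lemma \ref{lem:smooth}, $v(\ts-,\cdot)$ extends smoothly from the right to $[\ys,\infty)$. Its values and derivatives at $\ys$ will always refer to this extension.

The same lemma bounds each derivative of $v(t,\cdot)$ on $[\gamma_t,\infty)$, uniformly for $t$ near $\ts$. So $|v(t,\gamma_t+x)|\le Cx$ and $\partial_yv(t,\gamma_t+x)\le Cx$ for $x>0$. Pass to the limit along the same sequence and then let $x\downarrow0$. Together with \eqref{MG} and \eqref{Gzero}, this gives
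\begin{equation}\label{first}
v(\ts-,\ys)=0,\qquad\partial_yv(\ts-,\ys)\le0,\qquad M_{\ts-s}=b_{\ts}+O(s).
\end{equation}
We must show that the zero at $\ys$ is simple. Since $v(\ts-,\cdot)$ need not be analytic there, we begin by showing that its order is finite.

\begin{lem}[Finite order]\label{lem:order}
Let $m$ be the value of $N$ just before $\ts$. The zero of $v(\ts-,\cdot)$ at $\ys$ has order at most $m+1$.
\end{lem}

\begin{proof}
The derivatives of the Gaussian density are linearly independent. So there are $\psi_0,\dots,\psi_{m+1}\in C_c^\infty(\mathbb R)$ for which the matrix $(\partial^jP_1\psi_k(0))_{0\le j,k\le m+1}$ is invertible. Put
\[
\varphi_k(z)=\psi_k\bigl((z-\ys)/\sqrt\delta\bigr),\qquad w_k=Q_{\ts-\delta,\ts-}\varphi_k .
\]
By \eqref{sepstar}, the $\varphi_k$ are supported in $(g_{\ts-\delta},\infty)$ for small $\delta$. By Lemma \ref{lem:smooth}, $\delta^{j/2}\partial^jw_k(\ys)\to\partial^jP_1\psi_k(0)$ as $\delta\downarrow0$. Fix $\delta$ so small that the Taylor polynomials of degree $m+1$ of the $w_k$ at $\ys$ span all polynomials of that degree.

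Suppose that $v(\ts-,\ys+x)=O(x^{m+2})$. For small $\eta>0$, choose coefficients $c_k=O(\sqrt\eta)$ such that $w=\sum c_kw_k$ has Taylor polynomial $\sqrt\eta\prod_{i=1}^{m+1}(x-i\eta)$. At the points $x=(i+\frac12)\eta$, $0\le i\le m+1$, this polynomial alternates in sign and has size of order $\eta^{m+3/2}$. Both $v$ and the Taylor remainder are $O(\eta^{m+2})$ there. Hence $v(\ts-,\cdot)-w$ has at least $m+1$ sign changes.

On the other hand, $v(\ts-\delta,\cdot)$ has exactly $m$ zeros, all simple. So $v(\ts-\delta,\cdot)-\sum c_k\varphi_k$ has $m$ sign changes when $\eta$ is small. This contradicts Lemma \ref{lem:sturm}, applied to $u(\ts-\delta)+\sum c_k\varphi_k$ with the same boundary $g$.
\end{proof}

Call $(t,y)$ a \emph{degenerate contact} if $g_{t-s}\le y-s^{1/3}$ for all small $s>0$, $\Phi(t-,y)=b_t$, and $v(t-,\cdot)$ vanishes at $y$, from the right, to a finite order $n\ge2$. The place and time of such a point, and hence the value of $b$ there, could be predicted far more accurately than Brownian motion allows.

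\begin{lem}[No degenerate contacts]\label{lem:nodeg}
Almost surely, there is no degenerate contact.
\end{lem}

\begin{proof}
Fix $n\ge2$ and $R\ge1$. It suffices to exclude contacts $(t_0,y_0)$ of order $n$ with $t_0\in[1/R,R]$, $|y_0|\le R$ and $|\partial_y^nv(t_0-,y_0)|\ge1/R$. Let $h>0$ be small. For each grid time $t_k=kh\in[1/(2R),R]$, define
\[
\Psi_k(t,y)=P_{t-t_k}\Phi(t_k)(y),\qquad F_k=(\partial_y^{n-1}\Psi_k,\ \partial_y^n\Psi_k)
\]
on the rectangle $\mathcal R_k=[t_k+h,t_k+4h]\times[-R-1,R+1]$. These functions are $\mathcal F_{t_k}$-measurable. The gradient of $\Psi_k$ and the $C^2$ norm of $F_k$ are bounded by $h^{-C_1}$. Here and below, the exponents $C_i$ depend only on $n$, and $h$ is small enough. By the heat equation,
\[
\det DF_k=\tfrac12\bigl((\partial_y^{n+1}\Psi_k)^2-\partial_y^n\Psi_k\,\partial_y^{n+2}\Psi_k\bigr).
\]
Let $\eps=h^A$, with $A$ to be chosen large, and set
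\begin{align*}
\mathcal B_k&=\bigl\{(t,y)\in\mathcal R_k:\ |F_k|\le2\eps h^{-C_1},\ \det DF_k\ge1/(4R^2)\bigr\},\\
\mathcal B_k'&=\bigl\{(t,y)\in\mathcal B_k:\ |b_t-\Psi_k(t,y)|\le\eps^{1/3}\bigr\}.
\end{align*}

Divide $\mathcal R_k$ into at most $h^{-C_2}$ rectangles, so small that $F_k$ is injective on each one that meets $\mathcal B_k$. This is possible because $\|DF_k^{-1}\|\le CR^2h^{-C_1}$ on $\mathcal B_k$ and $DF_k$ is Lipschitz with constant $Ch^{-C_1}$. Changing variables on each piece gives the area bound $|\mathcal B_k|\le\eps^2h^{-C_3}$. Given $\mathcal F_{t_k}$, the density of $b_t$ is at most $Ch^{-1/2}$ for $t\ge t_k+h$. So $\mathbb E|\mathcal B_k'|\le\eps^{7/3}h^{-C_3-1}$, and Markov's inequality yields
\begin{equation}\label{area}
\mathbb P\bigl(|\mathcal B_k'|\ge\eps^2\text{ for some }k\bigr)\le\eps^{1/3}h^{-C_3-3}.
\end{equation}
For $A$ large, this tends to zero with $h$.

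Now suppose that a contact $(t_0,y_0)$ as above exists, and choose $k$ with $t_0-t_k\in[2h,3h]$. By Lemma \ref{lem:smooth}, the $y$-derivatives of $\Psi_k$ of orders $0$ to $n+2$ at $(t_0,y_0)$ agree with those of $\Phi(t_0-,\cdot)$ up to errors $O(\exp(-ch^{-1/3}))$. Hence, at this point, $F_k$ and $\Psi_k-b_{t_0}$ are $o(\eps)$, and $\det DF_k\ge1/(3R^2)$. The path $b$ is locally H\"older of order $2/5$. So, with $A$ fixed large, the square of side $\eps$ centred at $(t_0,y_0)$ lies in $\mathcal B'_k$ for all small $h$. By \eqref{area} and Fatou's lemma, this has probability zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) and (ii)]
Let $\ts$ be critical. By \eqref{Phi}, \eqref{sepstar} and Lemmas \ref{lem:order} and \ref{lem:nodeg}, the zero in \eqref{first} is simple. Thus $\kappa=-\partial_yv(\ts-,\ys)>0$. It follows that $\Phi(\ts-,\cdot)<b_{\ts}$ just to the right of $\ys$, so $\ts$ is a blow-up time by \eqref{PJC2}. Conversely, every blow-up time is critical by Lemma \ref{lem:noncrit}.

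By \eqref{PJC2}, the analytic function $\Phi(\ts-,\cdot)-b_{\ts}$ passes from negative to positive values at $g_{\ts}$. Its zero there has odd order. An order of three or more would make $(\ts,g_{\ts})$ a degenerate contact, so $v(\ts-,g_{\ts})>0$. Also $u(\ts-,g_{\ts})>0$, and (i) follows.

For (ii), Proposition \ref{prop:sep} and \eqref{first} show that, for each $\beta\in(\frac12,1)$ and all small $s$,
\begin{equation}\label{bG}
b_{\ts}-b_{\ts-s}=G_{\ts-s}+O(s)=(1+o(1))\,G_{\ts-s}\ge\tfrac12s^\beta .
\end{equation}
Since $b=-\sigma B^0$, this proves (ii).
\end{proof}

\subsection{The rate and its scaling limit}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Translate so that $\ts=0$, $\ys=0$ and $b_0=0$. Then
\[
\Lambda_{0-}-\Lambda_{-s}=b_{-s}-g_{-s}.
\]
Put $J(s)=\sigma I(s)=\min_{s\le r\le\delta}(-b_{-r})$. By \eqref{bG} and the H\"older continuity of $b$, we have $J(s)=s^{1/2+o(1)}$. Let $d=\sqrt{2J(s)/\kappa}=s^{1/4+o(1)}$. We must show that $\Lambda_{0-}-\Lambda_{-s}\sim d$.

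Take $p=0.27$ in \eqref{sepstar}. For small $r$ and $s'$, and $z\ge-r^p/2$, we have $z-g_{-r-s'}\ge(s')^p/2$. So Lemma \ref{lem:smooth} bounds each $y$-derivative of $v$ uniformly on this region, and the heat equation then bounds the time derivatives. Expanding first in time along $z=0$ and then in space gives
\begin{equation}\label{taylor}
\Phi(-r,z)=-\tfrac12\kappa z^2+O(r+|z|^3)\qquad\text{for }|z|\le r^p/2 .
\end{equation}

\emph{Upper bound.} Let $z=g_{-r}$ with $r$ small. Then $r\le|z|^3$ by \eqref{sepstar}. Apply \eqref{Phi} from time $-|z|^3$. At that time \eqref{taylor} holds on $[-2|z|,2|z|]$, because $3p<1$, and the Gaussian mass outside this interval is smaller than any power of $|z|$. Hence
\[
b_{-r}=\Phi(-r,z)\le\bE\,\Phi\bigl(-|z|^3,z+B_{|z|^3-r}\bigr)=-\tfrac12\kappa z^2+O(|z|^3).
\]
Choose $r\in[s,\delta]$ with $-b_{-r}=J(s)$. Then $r\to0$ as $s\to0$, so $|g_{-r}|\le(1+o(1))d$. As $\Lambda$ is increasing,
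\[
\Lambda_{0-}-\Lambda_{-s}\le\Lambda_{0-}-\Lambda_{-r}\le|g_{-r}|\le(1+o(1))d .
\]

\emph{Lower bound.} Fix $\eta\in(0,\frac14)$ and put $r=s^{9/10}$. Then $d=o(r^p)$, and $r$, $d^3$ and $r/d$ are all $o(J(s))$. Apply Lemma \ref{lem:speed} on $[-r,-s]$ with $D=\eta d$ and $y=-(1-3\eta)d$. By \eqref{taylor} we can take $c=-(1-\eta)^2J(s)-o(J(s))$. The other hypotheses hold because $b\le-J(s)$ on this interval and $g_{-r}\le-r^p$. We conclude that $g_{-s}<-(1-3\eta)d$. Since $b_{-s}=o(d)$ and $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By countable additivity we may assume that $\ts=S_q>q$ on $E$ for a fixed $q$. Let $\mathcal C$ be the event that $S_q>q$ is critical, and put $\underline G(s)=\min_{q\le t\le S_q-s}G_t$. By \eqref{bG}, $\underline G(s)\sim\sigma I(s)$ on $\mathcal C$. In view of Theorem \ref{thm:main}(iii), it suffices to show that $\eps^{-1/2}\underline G(\eps s)$ converges in law to $\sigma\max_{r\le s}W_r$ under $\mathbb P(\,\cdot\mid E)$.

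Fix $x>0$ and let $\ell=x\sqrt\eps$. The process $w_s=\eps^{-1/2}(b_{T_\ell+\eps s}-b_{T_\ell})$ has the law of $\sigma W$ and is independent of $\mathcal F_{T_\ell}$. Let $H_a$ be its first passage time to level $a$. Then $H':=(S_q-T_\ell)/\eps\le H_x$ by \eqref{passage}. On $\mathcal C$, for small $\eps$, \eqref{first} gives
\[
\eps^{-1/2}G_{T_\ell+\eps s}=x-w_s+O(\sqrt\eps\,H_x)\qquad\text{for }0\le s<H'.
\]
The left-hand side tends to zero as $s\uparrow H'$, so $H_x-H'\to0$ in probability on $\mathcal C$. Since $G>\ell$ before $T_\ell$, it follows that
\[
x\wedge\eps^{-1/2}\underline G(\eps s)-\Bigl(x-\max_{[0,(H_x-s)^+]}w\Bigr)\to0
\]
in probability on $\mathcal C$, locally uniformly in $s$. The process in brackets is the inverse of $a\mapsto H_x-H_{x-a}$, $0\le a\le x$. Passage times have stationary independent increments, so it has the law of $x\wedge\sigma\max_{r\le s}W_r$.

The independence of $w$ from $\mathcal F_{T_\ell}$ gives the convergence conditionally on any event in $\mathcal G=\bigvee_\ell\mathcal F_{T_\ell}$ that is contained in $\mathcal C$. Both $\mathcal C$ and $\underline G$ are $\mathcal G$-measurable, so conditioning on $\mathcal G$ extends it to $E$. Finally let $x\to\infty$.
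\end{proof}

\subsection{Separation of the boundary from the critical curve}\label{sec:sep}

We now prove Proposition \ref{prop:sep}, in two steps. First, the noise produces a time scale on which the gap is very large, and below which it does not shrink too fast. Second, a pathwise argument shows that one such scale forces separation on all smaller ones.

\begin{lem}[A good scale]\label{lem:scale}
Let $\beta\in(\frac12,1)$ and $A>0$. Almost surely, for every critical time $\ts$ there are arbitrarily small $h>0$ such that
\begin{equation}\label{good}
G_{\ts-s}\ge A\sqrt h\,(s/h)^\beta\qquad\text{for all }s\in(0,h].
\end{equation}
\end{lem}

\begin{proof}
Fix $q$, write $\tau_j=T_{2^{-j}}$, and let $\eps=1/(8A^2)$. Consider the events
\[
\mathcal A_n=\bigl\{\tau_{j+1}-\tau_j\le\eps4^{-n}2^{-(j-n)/\beta}\text{ for all }j\ge n\bigr\}.
\]
By \eqref{passage}, the strong Markov property and the reflection principle,
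\[
\mathbb P(\mathcal A_n\mid\mathcal F_{\tau_n})\ge\prod_{i\ge0}\mathbb P\Bigl(|W_1|\ge\sigma^{-1}\eps^{-1/2}\,2^{-i(1-1/(2\beta))}\Bigr).
\]
The product does not depend on $n$, and it is positive because $\beta>\frac12$. For each $n_0$, the conditional probability of $\bigcup_{n\ge n_0}\mathcal A_n$ given $\mathcal F_{\tau_k}$ is therefore bounded away from zero as $k\to\infty$. By L\'evy's zero--one law, this union has probability one. So infinitely many $\mathcal A_n$ occur.

Suppose that $\ts=S_q>q$ and that $\mathcal A_n$ occurs with $n$ large. Put $h=2\eps4^{-n}$. Summing the increments gives $\ts-\tau_j\le h2^{-(j-n)/\beta}$ for $j\ge n$. For $s\in(0,h]$, choose $j>n$ with $2^{-(j-n)/\beta}<s/h\le2^{-(j-1-n)/\beta}$. Then $q\le\ts-s<\tau_j$, and so
\[
G_{\ts-s}>2^{-j}\ge2^{-n-1}(s/h)^\beta=A\sqrt h\,(s/h)^\beta.\qedhere
\]
\end{proof}

\begin{lem}[One good scale suffices]\label{lem:boot}
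Let $\frac14<p<\frac12$ and $\frac12<\beta<\min(2p,1-p)$. There is $A=A(K,p,\beta)$ with the following property. Suppose that $N$ is a positive constant on $(\ts-2h,\ts)$, that $u\le K$ at these times, and that \eqref{good} holds. Then
\[
\gamma_t-g_r\ge\sqrt h\,\bigl((\ts-r)/h\bigr)^p\qquad\text{for }\ts-h\le r\le t<\ts .
\]
\end{lem}

\begin{proof}
Parabolic scaling preserves the values of $u$, and $\alpha$ will not enter the argument. So we may take $\ts=0$ and $h=1$. Below, $C$ depends only on $K$ and $p$. The function
\[
m(t)=\min_{-1\le r\le t}\frac{\gamma_t-g_r}{|r|^p}
\]
is continuous on $[-1,0)$, and $m(-1)\ge G_{-1}\ge A>1$. If the lemma fails, there is a first time $t$ with $m(t)=1$. We show that $m(t)\ge2$ when $A$ is large, which is a contradiction. Write $y=\gamma_t$ and $\lambda=8^{1/p}$.

\emph{Step 1: the gap relative to $M_t$.} For $t'\in(-1,t]$ we have $m(t')\ge1$, so $g_{t'-s}\le\gamma_{t'}-s^p$ for $0<s\le1+t'$. Lemma \ref{lem:smooth} and \eqref{MG} give $|M'_{t'}|\le C(1+t')^{-1/2}$. Integrating, $M_r-M_t\le C|r|$ for $r\in[-1,t]$. Thus
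\begin{equation}\label{Mt}
M_t-b_r\ge G_r-C|r|\ge(A-C)|r|^\beta\qquad\text{for }r\in[-1,t].
\end{equation}

\emph{Step 2: early times.} Let $r\le t$ with $|r|\ge1/(2\lambda)$. By \eqref{Phi} and $\partial_y\Phi\le1$,
\[
M_t\le P_{t-r}\Phi(r)(y)\le\Phi(r,y)+K\le b_r+(y-g_r)+K .
\]
Hence $y-g_r\ge(A-C)(2\lambda)^{-\beta}-K\ge2\ge2|r|^p$ for $A$ large.

\emph{Step 3: late times.} Let $r\le t$ with $|r|<1/(2\lambda)$, and put $r_0=\lambda r>-\frac12$. If $s\in[-\frac12,t]$ and $z\ge y-|s|^p/2$, then $m(t)=1$ implies
\[
z-g_{s-s'}\ge(|s|+s')^p-\tfrac12|s|^p\ge\tfrac12(s')^p\qquad\text{for }0<s'\le\tfrac12 .
\]
By Lemma \ref{lem:smooth}, $|\partial_yv|+|\partial_{yy}v|\le C$ at all such points $(s,z)$. We know that $\Phi(t,y)=M_t$ and $v(t,y)=0$. Integrating the heat equation along $[r_0,t]\times\{y\}$ gives $|\Phi(r_0,y)-M_t|+|v(r_0,y)|\le C|r_0|$. Taylor's formula then yields
\[
\Phi(r_0,z)\ge c:=M_t-C|r_0|^{2p}\qquad\text{for }|z-y|\le\tfrac12|r_0|^p .
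\]
Apply Lemma \ref{lem:speed} on $[r_0,r]$ with $D=|r_0|^p/8=|r|^p$ and with $y-2D$ in place of $y$. We have $g_{r_0}\le y-8D$, and the bound on $\Phi(r_0,\cdot)$ covers $[y-4D,y-D]$. By \eqref{Mt}, the remaining hypothesis holds provided that
\[
(A-C)|r|^\beta>C\lambda^{2p}|r|^{2p}+K\lambda|r|^{1-p}.
\]
Since $\beta<\min(2p,1-p)$, this is true for $A$ large, uniformly in $r$. Therefore $g_r<y-2|r|^p$.

Steps 2 and 3 together give $m(t)\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
Apply Lemma \ref{lem:scale} for all rational $\beta$ and all integers $A$. Given $p$ and $\beta$, choose $p'\in(\frac14,p)$ and a rational $\beta'$ with $\frac12<\beta'<\min(\beta,2p',1-p')$. Take $K\ge1$ to bound $u$ after time $\ts/2$. Lemmas \ref{lem:scale} and \ref{lem:boot} give both inequalities with exponents $p'$ and $\beta'$, up to positive constants. These constants are absorbed by passing to the larger exponents $p$ and $\beta$ and decreasing $h$.
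\end{proof}

\section{Regularity between the blow-ups}

By Theorem \ref{thm:main}, the only critical times are the blow-up times. Near any other time the system is locally in the weak feedback regime, and this allows us to complete its description.

\begin{thm}[Regularity of the loss]\label{thm:between}
There is $\theta>0$, depending only on $\rho$, such that the following hold almost surely.
\begin{enumerate}[(i)]
\item Every positive time that is not a blow-up time has a neighbourhood on which $L$ is H\"older of order $(1+\theta)/2$ and $V_t(x)\le Cx^\theta$ for all $x>0$, with some $C<\infty$.
\item At every blow-up time, $L_{\ts+s}-L_{\ts}=s^{1/2+o(1)}$ as $s\downarrow0$.
\item $L'_t=0$ for Lebesgue-almost every $t$.
\end{enumerate}
\end{thm}

As in the comparison argument of \cite{LS20}, we express the loss as the mass of a random interval:
\begin{equation}\label{loss}
\Lambda_{r+h}-\Lambda_r=\bE\int_{g_r}^{\xi}u(r,z)\,dz,\qquad\xi=\max_{0\le s\le h}(g_{r+s}-B_s).
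\end{equation}
Writing $\osc_Jb$ for the oscillation of $b$ on $J$, we have
\begin{equation}\label{xi}
0\le\xi-g_r\le\Lambda_{r+h}-\Lambda_r+\osc_{[r,r+h]}b+\max_{[0,h]}(-B).
\end{equation}

\begin{lem}[Local weak feedback]\label{lem:weak}
Let $J$ be an interval of times bounded away from zero. Suppose that $\sup_Jg<y_0$ and that $u\le c<1$ on $J\times(-\infty,y_0]$. Then, for all small $h$ and all $[r,r+h]\subset J$,
\[
\Lambda_{r+h}-\Lambda_r\le(1-c)^{-1}\bigl(\osc_{[r,r+h]}b+\sqrt h\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{loss}, the left-hand side is at most $c\,\bE(\xi-g_r)+K\,\bE(\xi-y_0)^+$. The last term is $O(h)$, uniformly in $r$. Insert \eqref{xi}, use $\bE\max_{[0,h]}(-B)\le\sqrt h$, and rearrange.
\end{proof}

We also need a form of Krylov's square root law \cite{Kry03}, and include its short proof. Extend $b$ by zero to negative times.

\begin{lem}[Square root law]\label{lem:sqrt}
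There is a universal constant $C_0$ such that, almost surely, for all large $n$ and all $t\in[0,n]$, at least half of the indices $j\in\{1,\dots,n\}$ satisfy
\[
\osc_{[t-2^{-j},t]}b\le C_0\sigma2^{-j/2}.
\]
\end{lem}

\begin{proof}
For fixed $t$, let $\chi_i=2^{i/2}\osc_{[t-2^{-i},t-2^{-i-1}]}b$ for $i<n$, and let $\chi_n=2^{n/2}\osc_{[t-2^{-n},t]}b$. These variables are independent, $\mathbb E e^{\chi_i/\sigma}$ is bounded by a universal constant, and
\[
\Sigma_n(t):=\sum_{j=1}^n2^{j/2}\osc_{[t-2^{-j},t]}b\le4\sum_{i=1}^n\chi_i .
\]
Thus $\mathbb P(\Sigma_n(t)>C\sigma n)\le8^{-n}$ for a universal $C$. By Borel--Cantelli, $\Sigma_n(t)\le C\sigma n$ for all $t\in4^{-n}\mathbb N\cap[0,n]$ and all large $n$. By L\'evy's modulus of continuity and a union bound over unit intervals, moving $t$ by at most $4^{-n}$ changes $\Sigma_n(t)$ by $O(2^{n/2}4^{-n/3})=o(1)$. The claim follows with $C_0=3C$.
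\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:between}]
(i) Let $t_0>0$ not be a blow-up time. It is not critical, so Lemma \ref{lem:noncrit} shows that Lemma \ref{lem:weak} applies around $t_0$ with some $c<1$. Combine this with Lemma \ref{lem:sqrt}. For $t$ near $t_0$ and $n$ large, there is a set $\mathcal J$ of at least $n/3$ indices $j\le n$ with
\[
g_t-g_{t-2^{-j}}\le(A-1)2^{-j/2},
\]
where $A$ depends only on $c$ and $\sigma$. Put $\zeta_j=2^{j/2}B_{2^{-j}}$. By \eqref{Q},
\[
u(t,g_t+x)\le K\,\bP(\zeta_j>-A\text{ for all }j\in\mathcal J)\qquad\text{for }0<x\le2^{-n/2}.
\]
The covariance matrix $(2^{-|i-j|/2})$ of $\zeta$ has norm at most $6$. Hence $\sum_{j\in\mathcal J}\min(1,(-A-\zeta_j)^+)$ is a $\sqrt{6|\mathcal J|}$-Lipschitz function of a standard Gaussian vector. Its mean is $a|\mathcal J|$ with $a=a(A)>0$, and it vanishes on the event above. By Gaussian concentration, that event has probability at most $\exp(-a^2n/36)$. It follows that $u(t,g_t+x)\le Cx^\theta$ for $t$ near $t_0$ and all $x>0$, with $\theta=\theta(c,\sigma)>0$.

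This bound shows that we can take $c=\frac12$ on a smaller neighbourhood. Repeating the argument, we obtain a $\theta$ that depends only on $\sigma$. Now \eqref{loss}, \eqref{xi} and Lemma \ref{lem:weak} give
\[
\Lambda_{r+h}-\Lambda_r\le C\,\bE(\xi-g_r)^{1+\theta}\le C\bigl(\osc_{[r,r+h]}b+\sqrt h\bigr)^{1+\theta}.
\]
The H\"older bound follows after decreasing $\theta$.

(ii) By Theorem \ref{thm:main}(i), $u(\ts,\cdot)$ lies between two constants in $(0,1)$ just to the right of $g_{\ts}$. Since $u(t)\le P_{t-\ts}u(\ts)$, Lemma \ref{lem:weak} applies on some interval $[\ts,\ts+\delta)$, and this gives the upper bound. For the lower bound, let $\bar b_s=\max_{0\le r\le s}(b_{\ts+r}-b_{\ts})$. In \eqref{loss} with $r=\ts$ and $h=s$, we have $\bP(\xi-g_{\ts}\ge\bar b_s)\ge\frac12$, as is seen by looking at the time of the maximum. So $\Lambda_{\ts+s}-\Lambda_{\ts}\ge c\,\bar b_s$ for small $s$. As $\ts$ is one of the countably many stopping times $S_q$, the strong Markov property gives $\bar b_s=s^{1/2+o(1)}$ almost surely.

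(iii) We use the following result of Mallein and Mi{\l}o\'s \cite[Thm.~1.1]{MM}. If $B$ and $W$ are independent standard Brownian motions and $\sigma\ne0$, there is a constant $\chi>\frac12$ such that, in probability as $T\to\infty$,
\[
\frac{\log\mathbb P(1+B_s\ge\sigma W_s\text{ for all }s\le T\mid W)}{\log T}\to-\chi .
\]
(Their statement also requires $B_T>\sigma W_T$. By the FKG inequality, this changes the conditional probability by a factor whose logarithm is tight.)

Fix $t>0$. By Lebesgue's differentiation theorem and Fubini's theorem, it suffices to show that $\Lambda'_t=0$ almost surely on the event that $\Lambda$ is differentiable at $t$. We may further assume that $|\Lambda_{t\pm s}-\Lambda_t|\le C_1s$ for $s\le\delta$, with deterministic $C_1$ and $\delta<t/2$. Then \eqref{Q} gives
\[
u(t,g_t+x)\le K\pi(x),\qquad\pi(x)=\bP\bigl(x+B_s+C_1s\ge b_{t-s}-b_t\text{ for all }s\le\delta\bigr).
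\]
By Girsanov's theorem and H\"older's inequality, $\pi(x)\le C_\lambda\pi_0(x)^\lambda$ for each $\lambda<1$, where $\pi_0$ is the same probability without the drift $C_1s$. By Brownian scaling and the cited result, $\pi_0(x)=x^{2\chi+o(1)}$ in probability. So there is $\eta>0$ such that $\pi(x)\le x^{1+\eta}$ with probability tending to one as $x\downarrow0$.

Choose $\eps>0$ with $(\frac12-\eps)(2+\eta)>1$, and put $x_h=h^{1/2-\eps}$. By \eqref{xi} with $r=t$, we have $\bE[\xi-g_t;\,\xi-g_t>x_h]=o(h)$. Since $\pi$ is increasing, \eqref{loss} gives
\[
\Lambda_{t+h}-\Lambda_t\le Kx_h\pi(x_h)+o(h).
\]
The right-hand side is $o(h)$ in probability, so $\Lambda'_t=0$.
\end{proof}

\end{document}
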